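# Intertwining operators, Fargues–Scholze parameters, and the local Langlands correspondence for groups of classical type

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $p$-adic reductive group, we show that the poles of the standard intertwining operators are bounded by the $L$-function of the Fargues–Scholze parameter. We deduce that the Fargues–Scholze correspondence agrees with the endoscopic one for symplectic and quasi-split general spin groups over every $p$-adic field. This gives a canonical local Langlands correspondence for all quasi-split groups of classical type. For $\mathrm{GSp}_{2n}$ it gives a bijection between bounded Langlands parameters and Xu's packets.

## 1. Introduction

Mok and Peng [MP] express the spectral side of the stable local trace formula for real groups in terms of Langlands parameters. They use the Langlands correspondence, and the fact that the Weyl group $W_\pi^\circ$ defined by intertwining operators can be read off from the parameter. They note that the $p$-adic case requires a local Langlands correspondence. We prove a $p$-adic form of the inclusion $W^\circ_\pi\subset W^\circ_\phi$ for all groups, and use it to construct that correspondence for groups of classical type.

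Let $F/\mathbb Q_p$ be finite, with residue field of order $q$. Fix $\ell\ne p$ and $\overline{\mathbb Q}_\ell\cong\mathbb C$. Fargues and Scholze [FS] attach a semisimple parameter $\varphi_\pi:W_F\to{}^LG$ to each irreducible representation $\pi$ of $G(F)$. For a Langlands parameter $\psi:W_F\times \mathrm{SL}_2\to{}^LG$, put
$$\psi^{ss}(w)=\psi(w,d_w),\qquad d_w=\mathrm{diag}(|w|^{1/2},|w|^{-1/2}).$$

### Previous results

The parameter $\varphi_\pi$ is known to be the semisimplification of the classical parameter in the following cases:

- $\mathrm{GL}_n$ and its inner forms [FS, HKW].
- $\mathrm{GSp}_4$, unitary groups and special orthogonal groups. Under restrictions on $F$ this is due to Hamann [Ha1], Bertoloni Meli–Hamann–Nguyen [BHN] and H. Peng [Pe]. For all $F$ it is due to Daniels–van Hoften–Kim–Zhang [DHKZ].

For tame supercuspidal representations, see also Cotner–Feng [CF].

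The proof in [DHKZ] needs a Shimura variety whose cohomology realizes the standard representation of $\widehat G$. As its authors explain, this is why it fails in type $C_n$ for $n\geq3$.

For $\mathrm{GSp}_{2n}$, Xu [X1] constructed tempered packets, but his construction attaches parameters to them only up to quadratic twist. The full correspondence was known for $n\le2$ [GT], with a weak form for $\mathrm{PGSp}_6$ [GS].

### New results

Let $P,P'$ be parabolic subgroups of $G$ with Levi factor $M$. Write $i_P$ for normalized induction and $J_{P'|P}$ for the standard intertwining operator. Let $\hat{\mathfrak n}_{P'|P}$ be the representation of ${}^LM$ on $\hat{\mathfrak n}_P/(\hat{\mathfrak n}_P\cap\hat{\mathfrak n}_{P'})$.

**Theorem A.** *Let $G$ be any connected reductive group over $F$, and let $\sigma$ be any irreducible smooth representation of $M(F)$. Then*
$$L(0,\hat{\mathfrak n}_{P'|P}\circ\varphi_{\sigma\otimes\chi})^{-1}\,J_{P'|P}(\sigma\otimes\chi)$$
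*is regular at every unramified character $\chi$ of $M(F)$.*

**Theorem B.** *Let $G$ be $\mathrm{Sp}_{2n}$, or a quasi-split $\mathrm{GSpin}_n$ or $\mathrm{SO}_n$, over any $p$-adic field. For every irreducible $\pi$, the parameter $\varphi_\pi$ is the semisimplification of the parameter of Arthur and Mœglin. In the even orthogonal and even spin cases, the latter is defined only up to the outer automorphism, and the equality is meant in that sense.*

The cases $\mathrm{Sp}_{2n}$ and $\mathrm{GSpin}_n$ are new outside low rank. For $\mathrm{SO}_n$ we obtain a new proof that uses no Shimura variety attached to $G$.

Say that a quasi-split group $G$ is *of classical type* if $G_{sc}$ is a product of Weil restrictions of groups $\mathrm{SL}_n$, $\mathrm{SU}_n$, $\mathrm{Spin}_n$ and $\mathrm{Sp}_{2n}$. The center and isogeny type are arbitrary. Only exceptional and triality factors are excluded.

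**Theorem C.** *Let $G$ be quasi-split of classical type. For each irreducible tempered $\pi$ there is a unique bounded parameter $\psi_\pi$ with $\psi_\pi^{ss}=\varphi_\pi$. Moreover:*

1. *The map $\pi\mapsto\psi_\pi$ is onto the bounded parameters, with finite fibres $\Pi_\psi$. The parameter $\psi_\pi$ is discrete exactly when $\pi$ is square-integrable modulo the center.*
2. *Each $\Pi_\psi$ supports a stable character with all coefficients positive. Every stable tempered virtual character is a sum of stable virtual characters supported on single fibres.*
3. *For $G=\mathrm{GSp}_{2n}$, the fibres $\Pi_\psi$ are exactly Xu's packets.*

By the Langlands classification on both sides [SZ], this map extends to a finite-to-one surjection from all irreducible representations to all Langlands parameters. The extension lifts $\pi\mapsto\varphi_\pi$.

**Method.** A pole of the intertwining operator forces a first-order deformation of $i_P\sigma$ to split. If $\hat{\mathfrak n}\circ\varphi_\sigma$ has no invariants, we construct a natural transformation from the identity to the adjoint Hecke operator that detects this deformation. This proves Theorem A. Now take $M=\mathrm{GL}_d\times G$. Theorem A shows that every summand of a supercuspidal endoscopic parameter occurs in $\varphi_\pi$, and counting dimensions gives equality.

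**Scope.** Theorem A uses no endoscopy. Theorems B and C take the cited endoscopic classifications as input and inherit their hypotheses. In particular, [A2], [X1] and the unitary case of [DHKZ] rest on the twisted weighted fundamental lemma. We do not prove endoscopic character identities for the labelling in Theorem C.

## 2. Hecke operators

### 2.1. Two cited results

**(F1)** [FS, Theorem I.9.6, §§IX.6–7]. The map $\pi\mapsto\varphi_\pi$ agrees with class field theory for tori and with the semisimplified Langlands correspondence for $\mathrm{GL}_n$. It is compatible with twisting, central characters, products, Weil restriction and normalized parabolic induction. If $G'\to G$ induces an isomorphism of adjoint groups, then the constituents of $\pi|_{G'(F)}$ have as parameter the image of $\varphi_\pi$.

**(F2)** (Hansen [Han, Theorem 1.1]). Excursion operators preserve stable distributions. They separate semisimple parameters. Hence, if a virtual character $\sum a_\pi\Theta_\pi$ is stable, so is $\sum_{\varphi_\pi=\varphi}a_\pi\Theta_\pi$ for each $\varphi$.

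### 2.2. Coefficients

Let $E/\mathbb Q_\ell$ be a finite extension containing $\sqrt q$, with ring of integers $\mathcal O$. We enlarge $E$ when needed. For a small v-stack $S$, let $\mathcal D(S)$ be the $\ell$-adically complete category $D_{\text{ét}}(S,\mathcal O)$ of [Sc, §26], with its Hom groups tensored with $E$. Thus all sheaf operations are performed with torsion coefficients, followed by passage to the limit and inversion of $\ell$.

An admissible $\mathcal O$-lattice in a representation of $G(F)$ defines an object of $\mathcal D(\mathrm{Bun}_G)$, by extension by zero from $[*/G(F)]$. This object is nonzero if the lattice is nonzero.

Write ${}^LG=\widehat G\rtimes Q$, with $Q$ a finite quotient of $W_F$. By [FS, §IX.2], each $V\in\mathrm{Rep}_E(({}^LG)^I)$ gives an endofunctor $T_V$ of $\mathcal D(\mathrm{Bun}_G)$ with an action of $W_F^I$. The assignment $V\mapsto T_V$ is monoidal and functorial in the finite set $I$. In particular, $T_V$ is identified with the functor attached to the restriction of $V$ to the diagonal.

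### 2.3. Vector-valued excursion operators

The following is the vector-valued form of V. Lafforgue's construction [Laf].

Fix $\gamma=(\gamma_1,\dots,\gamma_r)\in W_F^r$. Let ${}^LG$ act on $Y_G=({}^LG)^r$ by simultaneous conjugation. Let $V\in\mathrm{Rep}({}^LG)$, and let $f:Y_G\to V$ be an equivariant regular map.

A *presentation* of $f$ consists of a representation $U$ of $({}^LG)^{\{0,\dots,r\}}$ and diagonally equivariant maps $\alpha:\mathbf 1\to U$ and $\beta:U\to V$ such that
$$f(g_1,\dots,g_r)=\beta\big((1,g_1,\dots,g_r)\alpha\big).$$
There is a canonical presentation. Take $\alpha$ to be the function $f(g_1g_0^{-1},\dots,g_rg_0^{-1})$, take $U$ to be the span of its right translates, and take $\beta$ to be evaluation at $1$.

For $A\in\mathcal D(\mathrm{Bun}_G)$, define
$$f_A:\ A\xrightarrow{\alpha}T_UA\xrightarrow{(1,\gamma)}T_UA\xrightarrow{\beta}T_VA .$$
This is independent of the presentation, because the subrepresentation generated by $\alpha$ in any presentation maps onto the canonical one. It is natural in $A$ and $V$, and linear in $f$. Tensoring presentations gives
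$$(f\otimes f')_A=T_V(f'_A)\circ f_A.\tag{2.1}$$

For $V=\mathbf 1$ these are excursion operators. Let $\varphi$ be a semisimple parameter. We say that $A$ *has parameter* $\varphi$ if, for every $\gamma$, each invariant function $a$ with $a(\varphi(\gamma))=0$ gives a nilpotent endomorphism $a_A$.

Let $Z_\varphi\subset Y_G$ be the reduced fibre of $Y_G\to Y_G/\!/{}^LG$ through $\varphi(\gamma)$.

**Lemma 2.1.** *Suppose that $A$ has parameter $\varphi$.*

(a) *If $f$ vanishes on $Z_\varphi$, then $(f^{\otimes k})_A=0$ for large $k$. If also $A\neq0$, then $f_A$ has no left inverse.*

(b) *If $e\in E[W_F]$ annihilates $V\circ\varphi$, then $e$ acts nilpotently on $T_VA$.*

Part (b) is a variant of a result of Koshikawa [Ko].

*Proof.* (a) Let $\mathfrak m$ be the maximal ideal of $\varphi(\gamma)$ in the ring of invariants. It is finitely generated, so some power $\mathfrak m^n$ kills $A$. By the Nullstellensatz, for large $k$ the coordinates of $f^{\otimes k}$ lie in the ideal generated by $\mathfrak m^n$. Complete reducibility then gives
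$$f^{\otimes k}=\sum_j f_j\,a_j,\qquad a_j\in\mathfrak m^n,$$
with each $f_j$ equivariant. So $(f^{\otimes k})_A=0$ by (2.1).

This morphism is the composite of the maps $T_V^j(f_A)$ for $0\le j<k$. If $f_A$ has a left inverse, so does the composite, and then $A=0$.

(b) An equivariant map $h:Y_G\to\mathrm{End}(V)$ gives an endomorphism
$$T_VA\xrightarrow{T_V(h_A)}T_{V\otimes \mathrm{End}(V)}A\xrightarrow{\mathrm{ev}}T_VA.$$
By (2.1), this assignment is an algebra homomorphism.

It sends $h=g_i$ to the action of $\gamma_i$. To see this, present $h$ with $V$ at the index $i$ and $V^\vee$ at the index $0$, and place the outer copy of $V$ at the index $0$. Evaluation then commutes with $(1,\gamma)$, and the triangle identity for duals gives the claim.

Write $e=\sum c_i\gamma_i$ and take $h=\sum c_ig_i$. The characteristic polynomial of $h$ is invariant, and $h(\varphi(\gamma))=0$. Hence $h^{\dim V}$ vanishes on $Z_\varphi$. Now apply (a). ∎

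## 3. Hecke operators and parabolic induction

Let $P=MN$ be a parabolic subgroup, and let $\xi\in X^*(M)$ be the determinant of the action on $\mathrm{Lie}\,N$. It defines a cocharacter $\hat\xi$ of $Z(\widehat M)^Q$ whose centralizer in $\widehat G$ is $\widehat M$. For $V\in\mathrm{Rep}(({}^LG)^I)$, let $V=\bigoplus_d V_d$ be the weight decomposition under the diagonal action of $\hat\xi$.

Consider
$$\mathrm{Bun}_M\xleftarrow{\ \mathfrak q\ }\mathrm{Bun}_P\xrightarrow{\ \mathfrak p\ }\mathrm{Bun}_G,\qquad \mathrm{Eis}=\mathfrak p_!\mathfrak q^*$$
(see [HHS] for the geometry of these maps). The preimage of $[*/M(F)]$ is $[*/P(F)]$, which is proper over $[*/G(F)]$. Hence
$$\mathrm{Eis}(\sigma\otimes\delta_P^{1/2})=i_P\sigma.$$

Let $T^M_V$ denote the Hecke operators of $M$, with each Weil group action twisted by the central cocycle that is the parameter of $\delta_P^{-1/2}$. This is the twist of [FS, §IX.7.1]. We always use these twisted operators for $M$. Section 2.3 applies to them unchanged, and $\sigma\otimes\delta_P^{1/2}$ now has parameter $\varphi_\sigma$.

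The next filtration goes back to Braverman–Gaitsgory [BG]. On the Fargues–Fontaine curve, compare [Ha2] and the proof of [FS, Theorem IX.7.2].

**Proposition 3.1.** *For $A\in\mathcal D(\mathrm{Bun}_M)$ there are $W_F^I$-equivariant objects and maps*
$$T_V\mathrm{Eis}(A)\xleftarrow{\ \iota\ }\mathcal F_V(A)\xrightarrow{\ \rho\ }\mathrm{Eis}(T^M_{V_0}A).$$
*They are functorial in $V$ and compatible with restriction to the diagonal. For $V=\mathbf 1$ both maps are the identity. The cones of $\iota$ and $\rho$ are finite equivariant extensions of shifts of the objects $\mathrm{Eis}(T^M_{V_d}A)$ with $d\ne0$.*

*Proof.* Let $\mathrm{Hck}^I_G$ be the Hecke stack, with projections $h_1,h_2$ to $\mathrm{Bun}_G$ and Satake sheaf $\mathcal S_V$. Put
$$\mathcal Y=\mathrm{Bun}_P\times_{\mathrm{Bun}_G,h_1}\mathrm{Hck}_G^I,$$
and let $K$ be the tensor product of the pullbacks of $A$ and $\mathcal S_V$ to $\mathcal Y$. Let $b:\mathcal Y\to\mathrm{Bun}_G\times(\mathrm{Div}^1)^I$ record the second bundle and the legs. Base change and the projection formula give $T_V\mathrm{Eis}(A)=b_!K$.

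By Beauville–Laszlo gluing, the map $\mathrm{Hck}_P^I\to\mathcal Y$ is locally a base change of $\mathrm{Gr}_P^I\to\mathrm{Gr}_G^I$. By [FS, Proposition VI.3.1], it decomposes $\mathcal Y$ into locally closed strata $\mathcal Y_d$, indexed by the total $\xi$-degree of the modification. Choose the sign of the index so that each union $\mathcal Y_{\ge d}$ is open. Only finitely many strata meet the support of $K$.

Define $\mathcal F_V(A)$ as the $!$-pushforward of $K|_{\mathcal Y_{\geq0}}$. Excision gives maps from it to $b_!K$ and to the $!$-pushforward of $K|_{\mathcal Y_0}$. Their cones are filtered by the contributions of the other strata.

To compute these contributions, factor $b$ on $\mathrm{Hck}^I_P$ as
$$\mathrm{Hck}_P^I\xrightarrow{\ g\ }\mathrm{Hck}_M^I\times_{h_2,\mathrm{Bun}_M}\mathrm{Bun}_P\longrightarrow\mathrm{Bun}_G\times(\mathrm{Div}^1)^I.$$
The map $g$ is locally a base change of $\mathrm{Gr}^I_P\to\mathrm{Gr}^I_M$. So $g_!\mathcal S_V$ is the pullback of the local constant term $\mathrm{CT}_P(\mathcal S_V)$. Here $L^+P$-equivariance descends to $L^+M$-equivariance because $L^+N$ is pro-unipotent.

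Under geometric Satake, $\mathrm{CT}_P$ shifted by the degree is restriction to $\widehat M$, compatibly with fusion, and with Weil action twisted as above [FS, Propositions VI.7.13 and VI.9.6, §§VI.11, IX.7.1]. The pullback of $A$ comes from the target of $g$. The projection formula and base change therefore identify the contributions of the strata with shifts of the objects $\mathrm{Eis}(T^M_{V_d}A)$. The stratum $\mathcal Y_0$ gives $\mathrm{Eis}(T^M_{V_0}A)$, with no shift.

These objects lie in the full triangulated subcategory of $W_F^I$-equivariant objects on $\mathrm{Bun}_G$ [FS, §§IV.7, IX.2]. Hence so does $\mathcal F_V(A)$. Each step is functorial in $\mathcal S_V$ and commutes with pullback along $\mathrm{Div}^1\to(\mathrm{Div}^1)^I$. ∎

Now let $f:Y_G\to V$ be equivariant. Since $\hat\xi$ fixes $Y_M$ pointwise, $f|_{Y_M}$ takes values in $V_0$. If $(U,\alpha,\beta)$ presents $f$, then its weight zero part presents $f|_{Y_M}$. The composite
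$$f^P_A:\ \mathrm{Eis}(A)\xrightarrow{\alpha}\mathcal F_U(A)\xrightarrow{(1,\gamma)}\mathcal F_U(A)\xrightarrow{\beta}\mathcal F_V(A)$$
therefore satisfies
$$\iota\circ f^P_A=f_{\mathrm{Eis}(A)},\qquad \rho\circ f_A^P=\mathrm{Eis}\big((f|_{Y_M})_A\big).\tag{3.1}$$
Taking $V=\mathbf 1$ shows that if $A$ has parameter $\varphi$, then so does $\mathrm{Eis}(A)$.

Assume from now on that $P\neq G$. Put $h_0=d\hat\xi(1)$, a nonzero ${}^LM$-invariant vector of $\hat{\mathfrak m}$. Fix an invariant linear form $\lambda$ on $\hat{\mathfrak m}$ with $\lambda(h_0)=1$. For a semisimple parameter $\varphi$ of $M$, consider the condition
$$(\hat{\mathfrak g}/\hat{\mathfrak m})^{\varphi(W_F)}=0.\tag{$*$}$$

**Proposition 3.2.** *Suppose that $A\in\mathcal D(\mathrm{Bun}_M)$ has a parameter $\varphi$ satisfying $(*)$. Then there is a morphism $r:T_{\hat{\mathfrak g}}\mathrm{Eis}(A)\to\mathrm{Eis}(A)$ such that, for every equivariant $f:Y_G\to\hat{\mathfrak g}$,*
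$$r\circ f_{\mathrm{Eis}(A)}=\mathrm{Eis}\big((\lambda\circ f|_{Y_M})_A\big).$$

*Proof.* The representation $\hat{\mathfrak g}\circ\varphi$ is semisimple. Choose $e\in E[W_F]$ acting on it as the projector onto the invariants. Since $e$ fixes $h_0$, it has augmentation $1$. By $(*)$, it kills $\hat{\mathfrak g}_d$ for $d\neq0$. By Lemma 2.1(b) and Proposition 3.1, it acts nilpotently on the cone of $\iota$.

Consequently, some power $e^k$ kills the kernel and cokernel of
$$\iota^*:\mathrm{Hom}(T_{\hat{\mathfrak g}}\mathrm{Eis}(A),\mathrm{Eis}(A))\to\mathrm{Hom}(\mathcal F_{\hat{\mathfrak g}}(A),\mathrm{Eis}(A)).$$
The morphism $r_0=\mathrm{Eis}(\lambda)\circ\rho$ is $W_F$-equivariant, and $W_F$ acts trivially on its target. Thus $r_0=r_0e^k$, so $r_0$ lies in the image of $\iota^*$. Choose $r$ with $r\iota=r_0$ and apply (3.1). ∎

## 4. Proof of Theorem A

For an irreducible representation $\sigma$ of $M(F)$, put $\sigma_z=\sigma\otimes z^{\mathrm{val}\circ\xi}$ and $\varphi=\varphi_\sigma$. By (F1), the parameter of $\sigma_z$ is
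$$\varphi_z(w)=\hat\xi(z)^{\deg w}\varphi(w),$$
where $\deg:W_F\to\mathbb Z$ corresponds to $\mathrm{val}$ under class field theory.

**Lemma 4.1.** *Assume $(*)$. There are a tuple $\gamma$ and an equivariant map $f:Y_G\to\hat{\mathfrak g}$ such that $f$ vanishes on $Z_\varphi$ and*
$$f(\varphi_z(\gamma))\equiv(z-1)h_0\pmod{(z-1)^2}.$$

*Proof.* The image of inertia under $\varphi$ is finite. So we can choose $\gamma$ such that the $\varphi(\gamma_i)$ generate $\varphi(W_F)$ and $\deg\gamma_1=1$. Put $y=\varphi(\gamma)$. Its orbit $O$ is closed because $\varphi$ is semisimple [Ri].

The stabilizer $H$ of $y$ is reductive, with Lie algebra $\mathfrak h=\hat{\mathfrak g}^{\varphi(W_F)}$. By $(*)$ we have $\mathfrak h\subset\hat{\mathfrak m}$. Since $h_0$ is central in $\hat{\mathfrak m}$ and lies in $\mathfrak h$, it follows that $h_0\in\mathfrak h^{H^\circ}$.

Let $\varpi:\hat{\mathfrak g}\to\mathfrak h\to\mathfrak h^{H^\circ}$ be the composite of the two projections onto invariants. Identify $T_yY_G$ with $\hat{\mathfrak g}^r$ by right translation, and define the $H$-equivariant map
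$$u:T_yY_G\to\hat{\mathfrak g},\qquad u(x_1,\dots,x_r)=\varpi(x_1).$$
It kills $T_yO=\{(x-\mathrm{Ad}\,\varphi(\gamma_i)x)_i\}$. It sends the tangent vector $((\deg\gamma_i)h_0)_i$ of the curve $\varphi_z(\gamma)$ to $h_0$.

We claim that $u$ kills $T_yZ_\varphi$. By Luna's slice theorem [Lu], $Z_\varphi\cong{}^LG\times^H\mathcal N$, where $\mathcal N$ is the reduced nullcone of $H$ in $T_yY_G/T_yO$. Every $H^\circ$-invariant linear form vanishes on $\mathcal N$. So $T_yZ_\varphi/T_yO\cong T_0\mathcal N$ contains no trivial representation of $H^\circ$. Since $H^\circ$ acts trivially on the image of $u$, the claim follows.

Let $\mathcal I$ be the ideal of $Z_\varphi$. Differentiation maps $\mathcal I$ onto the sections of the homogeneous vector bundle on the closed affine orbit $O$ with fibre $(T_yY_G/T_yZ_\varphi)^\vee$. Tensor this surjection with $\hat{\mathfrak g}$ and take ${}^LG$-invariants. We obtain an equivariant $f$ that vanishes on $Z_\varphi$ and has $df_y=u$. ∎

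Let $\sigma_\varepsilon$ be the family $\sigma_z$ modulo $(z-1)^2$, with $\varepsilon=z-1$. It gives an extension
$$0\to i_P\sigma\to i_P\sigma_\varepsilon\to i_P\sigma\to0.\tag{4.1}$$

**Theorem 4.2.** *Let $\sigma$ be supercuspidal, with central character of finite order. If $\varphi_\sigma$ satisfies $(*)$, then (4.1) does not split.*

*Proof.* After enlarging $E$, the representation $\sigma$ has a finitely generated admissible $\mathcal O$-lattice [Vi, II.4]. Put
$$A=\sigma_\varepsilon\otimes\delta_P^{1/2},\qquad X=i_P\sigma,\qquad X_\varepsilon=i_P\sigma_\varepsilon=\mathrm{Eis}(A).$$

Suppose that (4.1) splits. The induced lattices are finitely generated [DHKM], so a splitting is defined over a finite extension of $E$ and has bounded denominators. It therefore gives morphisms $s:X\to X_\varepsilon$ and $t:X_\varepsilon\to X$ in $\mathcal D(\mathrm{Bun}_G)$ with
$$t\circ\varepsilon\circ s=\mathrm{id}_X.$$

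Excursion operators act on representations through the Bernstein center, compatibly with change of coefficients. An invariant function $a$ on $Y_M$ acts on each $\sigma_z\otimes\delta_P^{1/2}$ by the scalar $a(\varphi_z(\gamma))$. It therefore acts by this Laurent polynomial on the family over $E[z^{\pm1}]$, and by its reduction modulo $(z-1)^2$ on $A$. In particular, $A$ has parameter $\varphi$.

Take $f$ from Lemma 4.1. Then $\lambda\circ f|_{Y_M}$ acts on $A$ by $\varepsilon$. Proposition 3.2 gives a morphism $r$ with $r\circ f_{X_\varepsilon}=\varepsilon$. By naturality of $f$,
$$t\circ r\circ T_{\hat{\mathfrak g}}(s)\circ f_X=t\circ r\circ f_{X_\varepsilon}\circ s=t\circ\varepsilon\circ s=\mathrm{id}_X.$$
So $f_X$ has a left inverse. But $X$ is nonzero with parameter $\varphi$, and $f$ vanishes on $Z_\varphi$. This contradicts Lemma 2.1(a). ∎

We recall two facts due to Harish-Chandra and Silberger ([Si, §5.4], [Wa, IV.1]). Let $M$ be maximal and $\sigma$ supercuspidal.

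**(H1)** The poles of $J_{\bar P|P}(\sigma\otimes\chi)$ are simple. If there is a pole at $\chi=1$, then $N_G(M)(F)/M(F)$ has a nontrivial element $w$, we have $w\sigma\cong\sigma$, and $i_P\sigma$ is irreducible.

**(H2)** If $\sigma$ is unitary and $i_P(\sigma\otimes\delta_P^s)$ is reducible for some real $s\ne0$, then there is a pole at $\chi=1$.

**Corollary 4.3.** *Let $M$ be maximal and $\sigma$ supercuspidal. If $J_{\bar P|P}$ has a pole at $\sigma$, then $\hat{\mathfrak n}_P\circ\varphi_\sigma$ contains the trivial representation.*

*Proof.* The element $w$ of (H1) inverts the split central torus of $M\cap G_{der}$. So, after twisting by an unramified character of $G(F)$, we may assume that the central character of $\sigma$ has finite order. This twist does not change $\hat{\mathfrak n}_P\circ\varphi_\sigma$.

Since $w\xi=-\xi$, we have $w\sigma_z\cong\sigma_{1/z}$. Composing $J_{\bar P|P}$ with translation by $w$ gives a nonzero rational family of intertwining operators
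$$R(z):i_P\sigma_z\to i_P\sigma_{1/z}.$$
Multiply it by a power of $z-1$ so that it is regular and nonzero at $z=1$. As $i_P\sigma$ is irreducible, we may then scale it so that $R(1)=\mathrm{id}$.

Modulo $(z-1)^2$, the operator $R$ is an equivalence between (4.1) and the same extension with $\xi$ replaced by $-\xi$. So the class of (4.1) equals its own negative, and (4.1) splits.

By Theorem 4.2, condition $(*)$ fails. Finally, $\hat{\mathfrak g}/\hat{\mathfrak m}\cong\hat{\mathfrak n}_P\oplus\hat{\mathfrak n}_P^\vee$ is a semisimple representation of $W_F$, so $\hat{\mathfrak n}_P$ has a nonzero invariant vector. ∎

*Proof of Theorem A.* Embed $\sigma$ in a representation induced from a supercuspidal representation $\tau$ of a Levi subgroup $L\subset M$. Then $J_{P'|P}(\sigma\otimes\chi)$ is the restriction of a product of operators induced from rank one operators $J_\alpha(\tau\otimes\chi)$ [Wa, IV]. Here $\alpha$ runs over the reduced roots of $A_L$ in $N\cap\bar N'$. Correspondingly, $\hat{\mathfrak n}_{P'|P}=\bigoplus_\alpha\hat{\mathfrak n}_\alpha$ as a representation of ${}^LL$.

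Consider the regular function
$$D_\alpha(\chi')=L(0,\hat{\mathfrak n}_\alpha\circ\varphi_{\tau\otimes\chi'})^{-1}$$
on the torus of unramified characters of $L(F)$. By Corollary 4.3, it vanishes on the polar divisor of $J_\alpha$. That divisor is reduced by (H1), so $D_\alpha J_\alpha$ is regular.

Take the product over $\alpha$ and set $\chi'=\chi|_{L(F)}$. By (F1), $\prod_\alpha D_\alpha$ becomes $L(0,\hat{\mathfrak n}_{P'|P}\circ\varphi_{\sigma\otimes\chi})^{-1}$. ∎

## 5. Proof of Theorem B

Let $G$ be as in Theorem B, and let $\mathrm{std}$ be the standard representation of ${}^LG$. It carries a symmetric or alternating form, preserved up to a similitude character.

For an irreducible $\pi$ of a general spin group, let $\nu$ be the character of $W_F$ corresponding to the central character of $\pi$ on the central $\mathbb G_m$. In the other cases put $\nu=1$. Both parameters of $\pi$ have similitude character $\nu$. A semisimple parameter is determined by $\nu$ and its composite with $\mathrm{std}$, up to the outer automorphism in the even cases.

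Let $\Lambda(\pi)$ be the composite of $\mathrm{std}$ with the semisimplified endoscopic parameter. It remains to prove
$$\mathrm{std}\circ\varphi_\pi\cong\Lambda(\pi).\tag{5.1}$$

We use the following parts of Mœglin's classification [Mœ]. For $\mathrm{Sp}$ and $\mathrm{SO}$, see also [A2, X2]. In the even cases, packets and virtual characters are taken to be invariant under the outer automorphism.

**(K1)** If $\pi$ is a constituent of a representation $\tau\rtimes\pi_0$ induced from a Levi subgroup $\mathrm{GL}_d\times G_0$, then
$$\Lambda(\pi)=\varphi_\tau\oplus\Lambda(\pi_0)\oplus(\varphi_\tau^\vee\otimes\nu).$$
This is the description of $\Lambda$ by the extended cuspidal support.

**(K2)** The discrete series are partitioned into finite nonempty packets, indexed by the discrete parameters $\psi$. The stable virtual characters supported on a packet form a line, and every member of the packet occurs in a generator of this line.

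**(K3)** If $\psi$ is discrete and nontrivial on $\mathrm{SL}_2$, its packet has a member that is not supercuspidal. This follows from the compatibility of twisted transfer with Jacquet modules.

**(K4)** Let $\pi$ be unitary and supercuspidal, with parameter $\psi$ trivial on $\mathrm{SL}_2$. Then $\mathrm{std}\circ\psi=\bigoplus_i\varphi_{\tau_i}$ is an orthogonal sum, with the $\tau_i$ pairwise distinct unitary supercuspidal representations of general linear groups. Each $\tau_i|\det|\rtimes\pi$ is reducible.

We prove (5.1) by induction on the rank. For tori it is class field theory. We distinguish three cases. The treatment of the first two follows [DHKZ].

*Case 1: $\pi$ is not supercuspidal.* Then (5.1) follows from (K1), (F1) and the induction hypothesis.

In the remaining cases $\pi$ is supercuspidal. After twisting, assume it is unitary, and let $\psi$ be its parameter.

*Case 2: $\psi$ is nontrivial on $\mathrm{SL}_2$.* Decompose the stable character of the packet according to the value of $\mathrm{std}\circ\varphi_{\pi'}$. Each part is stable by (F2), and invariant under the outer automorphism by (F1). By (K2) there is only one part. So $\mathrm{std}\circ\varphi_{\pi'}$ is constant on the packet, and (K3) reduces us to Case 1.

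*Case 3: $\psi$ is trivial on $\mathrm{SL}_2$.* Let $\tau$ be one of the $\tau_i$, a representation of $\mathrm{GL}_d(F)$. Regard $M=\mathrm{GL}_d\times G$ as a maximal Levi subgroup of the larger group of the same type. By (K4) and (H2), the intertwining operator has a pole at $\tau\boxtimes\pi$. By Corollary 4.3, there is a nonzero invariant vector in
$$\hat{\mathfrak n}\circ\varphi_{\tau\boxtimes\pi}=\mathrm{Hom}(\mathrm{std}\circ\varphi_\pi,\ \varphi_\tau)\ \oplus\ \big(R(\varphi_\tau)\otimes\nu^{-1}\big).$$
Here $R=\wedge^2$ if the form on $\mathrm{std}$ is symmetric, and $R=\mathrm{Sym}^2$ if it is alternating.

The irreducible representation $\varphi_\tau$ is an orthogonal summand of $\mathrm{std}\circ\psi$. So it carries a nondegenerate form with similitude character $\nu$ and the same symmetry as the form on $\mathrm{std}$. By Schur's lemma it carries no such form of the opposite symmetry. Hence the second summand above has no invariants.

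Therefore $\varphi_\tau$ occurs in $\mathrm{std}\circ\varphi_\pi$. This holds for each of the pairwise distinct irreducible representations $\varphi_{\tau_i}$. Their dimensions add up to $\dim\mathrm{std}$, so (5.1) follows. ∎

## 6. Proof of Theorem C

### 6.1. Two standard facts about parameters

First, *a bounded parameter is determined by its semisimplification.* Indeed, $\psi(w,1)$ and $\psi(1,d_w)$ are the elliptic and hyperbolic parts of $\psi^{ss}(w)$. So $\psi^{ss}$ determines $\psi|_{W_F}$ and the neutral element of the $\mathfrak{sl}_2$-triple. By Malcev's theorem, two triples with the same neutral element in the reductive centralizer of $\psi(W_F)$ are conjugate.

Second, *a semisimple parameter $\varphi$ is the semisimplification of a discrete parameter if and only if its image $\bar\varphi$ in ${}^L(G_{sc})$ is.* Suppose $\bar\varphi=\bar\psi^{ss}$. Lift $\bar\psi|_{\mathrm{SL}_2}$ uniquely to $\theta:\mathrm{SL}_2\to\widehat G$. By uniqueness of the lift, the elements $\varphi(w)\theta(d_w)^{-1}$ centralize $\theta$. Together with $\theta$ they define a parameter $\psi$ with $\psi^{ss}=\varphi$. Discreteness means not factoring through a proper parabolic subgroup, so it depends only on $\bar\psi$. The converse is immediate.

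### 6.2. Discrete series

We prove the following statement for each quasi-split $G$ of classical type.

**(D)** *The map $\pi\mapsto\varphi_\pi$ sends the essentially square-integrable representations onto the set $\{\psi^{ss}:\psi\text{ discrete}\}$, with finite fibres.*

Write $G_{sc}$ as the derived group of a product $G^\flat$ of Weil restrictions of groups $\mathrm{GL}_n$, $\mathrm U_n$, $\mathrm{GSpin}_n$ and $\mathrm{Sp}_{2n}$. Statement (D) holds for $G^\flat$ by (F1), by [DHKZ] for $\mathrm U_n$, and by Theorem B with (K2). For even spin groups, surjectivity also uses equivariance under the outer automorphism.

We use three standard facts about restriction (see [Ta, §2]). An irreducible representation restricts to a finite sum of irreducible representations of $G_{sc}(F)$. It is essentially square-integrable exactly when these are square-integrable. If the derived group is simply connected, every irreducible representation of $G_{sc}(F)$ occurs in such a restriction.

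*Discreteness.* Let $\pi$ be essentially square-integrable. Choose a constituent $\pi_{sc}$ of its restriction, and a representation $\pi^\flat$ of $G^\flat(F)$ containing $\pi_{sc}$. By (F1), $\varphi_\pi$ and $\varphi_{\pi^\flat}$ have the same image in ${}^L(G_{sc})$. Now apply §6.1.

*Finiteness.* Fix $\varphi_\pi$. Twisting $\pi^\flat$ by a character of $(G^\flat/G_{sc})(F)$, we may arrange that $\varphi_{\pi^\flat}$ is one fixed lift of $\bar\varphi_\pi$. So $\pi^\flat$, and hence $\pi_{sc}$, lies in a finite set. The character of $Z(G)^\circ(F)$ on $\pi$ is also determined. The image of $Z(G)^\circ(F)\times G_{sc}(F)$ has finite index in $G(F)$, so there are finitely many possible $\pi$.

*Surjectivity.* Let $\psi$ be discrete. First suppose that $G_{der}=G_{sc}$. Lift $\bar\psi$ to ${}^LG^\flat$ by Labesse's theorem [Lab]. Choose an essentially square-integrable $\pi^\flat$ whose parameter is the semisimplification of this lift. Choose a representation $\pi$ of $G(F)$ that shares a constituent with $\pi^\flat$ on $G_{sc}(F)$. After conjugation, $\varphi_\pi$ and $\psi^{ss}$ differ by a cocycle in the dual torus of $G/G_{sc}$. Twisting $\pi$ by the corresponding character makes them equal.

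In general, take a $z$-extension $G_1\to G$ whose kernel $Z_1$ is an induced torus. Apply the previous paragraph to the image of $\psi$ in ${}^LG_1$. The resulting representation is trivial on $Z_1(F)$ by (F1), so it descends to a representation $\pi$ of $G(F)$.

The parameters $\varphi_\pi$ and $\psi^{ss}$ are conjugate by some $g\in\widehat G_1$. The image of $g$ in $\widehat Z_1$ is Galois-fixed. The Galois-fixed subgroup of $\widehat Z_1$ is connected, so this image lifts to a Galois-fixed central element of $\widehat G_1$. Dividing $g$ by that element, we may take $g\in\widehat G$. This proves (D).

### 6.3. Part (1)

A discrete parameter is bounded exactly when the associated character of $Z(G)^\circ(F)$ is unitary. So (D) and §6.1 settle the square-integrable case.

Levi subgroups of $G$ are again of classical type. Every tempered $\pi$ is a constituent of some $i_P\sigma$ with $\sigma$ square-integrable. By (F1), the image of $\psi_\sigma$ in ${}^LG$ is the required parameter $\psi_\pi$. It is discrete exactly when $P=G$.

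Conversely, every bounded $\psi$ comes from a bounded discrete parameter $\psi_M$ of a Levi subgroup, and the pair $(M,\psi_M)$ is unique up to conjugacy. Hence $\Pi_\psi$ consists of the constituents of the $i_P\sigma$ with $\sigma\in\Pi_{\psi_M}$. This set is finite and nonempty.

### 6.4. Part (2)

The second assertion follows from (F2) and §6.1.

For the first, parabolic induction preserves stability, so we may assume that $\psi$ is discrete. Let $\mathscr E$ be the space of elliptic tempered virtual characters with the given character on $Z(G)^\circ(F)$, equipped with the elliptic inner product. By Arthur [A1], there is an orthogonal decomposition
$$\mathscr E=\mathscr E^{st}\oplus\mathscr E^{un}.$$
Here $\mathscr E^{st}$ consists of the stable characters. The pseudo-coefficients of elements of $\mathscr E^{un}$ have vanishing stable orbital integrals.

The space $\mathscr E$ is also orthogonally graded by Fargues–Scholze parameters. By (F2), $\mathscr E^{st}$ is a graded subspace, and hence so is $\mathscr E^{un}$. By part (1), the piece indexed by $\psi^{ss}$ has orthonormal basis $\Pi_\psi$.

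Let $d(\pi)$ be the formal degree, and put $\Theta=\sum_{\pi\in\Pi_\psi}d(\pi)\Theta_\pi$. On the piece indexed by $\psi^{ss}$, pairing with $\Theta$ is evaluation of the pseudo-coefficient at $1$, by the Plancherel formula. Evaluation at $1$ is a stable distribution [Kot]. So $\Theta$ is orthogonal to $\mathscr E^{un}$, and is therefore stable.

### 6.5. Part (3)

Fix a bounded parameter $\psi_0$ of $\mathrm{Sp}_{2n}$ and a compatible unitary central character $\zeta$ of $\mathrm{GSp}_{2n}(F)$. Let $\widetilde\Pi$ be the set of irreducible representations with central character $\zeta$ whose restrictions have constituents in Arthur's packet $\Pi_{\psi_0}$.

The group $\mathscr X=\mathrm{Hom}(F^\times/F^{\times2},\mathbb C^\times)$ acts on $\widetilde\Pi$ by twisting. It also acts transitively on the lifts of $\psi_0$ with central character $\zeta$. Let $\mathscr X_0$ be the stabilizer of a lift. This is the group denoted $\alpha(\mathcal S_{\psi_0})$ in [X1].

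Xu proves the following [X1, Theorem 1.2 and the discussion preceding it]. Every member of $\widetilde\Pi$ has stabilizer $\mathscr X_0$, and
$$\widetilde\Pi=\bigsqcup_{\omega\in\mathscr X/\mathscr X_0}\Pi\otimes\omega$$
for a set $\Pi$ whose character sum is stable. Xu's packets are the sets $\Pi\otimes\omega$. Distinct members of $\Pi$ lie in distinct $\mathscr X$-orbits, so their restrictions to $\mathrm{Sp}_{2n}(F)$ have no common constituent.

Let $\Pi'\subset\Pi$ be a nonempty fibre of $\pi\mapsto\varphi_\pi$. By (F2), its character sum is stable. Restricting gives a nonzero stable character of $\mathrm{Sp}_{2n}(F)$ supported on $\Pi_{\psi_0}$. The stable tempered characters of $\mathrm{Sp}_{2n}(F)$ are spanned by the packet sums [A1, A2, Mœ]. So this restriction involves every member of $\Pi_{\psi_0}$, which forces $\Pi'=\Pi$.

Thus $\psi_\pi$ is constant on each of Xu's packets. By (F1), Theorem B and §6.1, it is a lift of $\psi_0$ with central character $\zeta$. We obtain an $\mathscr X$-equivariant map from Xu's packets in $\widetilde\Pi$ to these lifts. Both are transitive $\mathscr X$-sets with stabilizer $\mathscr X_0$, so the map is a bijection. ∎
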